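\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}

\title{Extremal Monotone Random Fields on Amenable Groups\\ are Factors of IID}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
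We show that an invariant random field on an amenable group satisfying the FKG lattice condition is a factor of IID if and only if it has completely positive entropy. In particular, every invariant extremal Gibbs measure of a monotone spin system on $\Z^d$ is isomorphic to a Bernoulli shift. For connected ferromagnetic pair interactions with bounded spins, ergodicity is enough. We prove the corresponding result for gradients of integer-valued height functions with convex potentials, which for nearest-neighbor models on $\Z^2$ gives Bernoullicity at every interior slope.
\end{abstract}

\section{Introduction}

We study which phases of a monotone lattice model can be generated equivariantly from independent randomness. Throughout, $\Gamma$ is a countably infinite amenable group acting freely, with finitely many orbits, on a set $V$. The main example is $\Z^d$ acting on its vertices or its edges. A $\Gamma$-invariant random field $X=(X_x)_{x\in V}$ is a \emph{factor of IID} if it has the law of an equivariant measurable function of IID labels on $\Gamma$. When $\Gamma=\Z^d$, or when the action on the field is essentially free, this is equivalent to being isomorphic to a (generalized) Bernoulli shift \cite{OW}.

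The \emph{Pinsker factor} of $X$ is its largest factor of entropy zero, and $X$ has \emph{completely positive entropy} if this factor is trivial. Every factor of IID has completely positive entropy. So does every field with a trivial tail, and hence every invariant extremal Gibbs measure. In general these properties do not imply Bernoullicity \cite{Orn}, even for Markov random fields on $\Z^2$ \cite{Hof}.

Sly and Zhang \cite{SZ} proved that the extremal stationary distributions of the voter model on $\Z^d$, $d\ge3$, are factors of IID. Addressing a problem of Lyons \cite{Lyo}, they conjectured the same for the free Ising model on a regular tree whenever it is extremal. This was proved in part of that range in \cite{NSZ}, and recently in all of it \cite{OA1}. The conjecture is an instance of a general question: for a monotone model, is extremality enough? We answer this question on all amenable groups.

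\begin{defn}
Let $\Lambda$ be finite. A measure on $\R^\Lambda$ is \emph{log-supermodular} if it has a density $p$, with respect to a product of $\sigma$-finite measures, satisfying the FKG lattice condition
\[
p(\xi\vee\xi')\,p(\xi\wedge\xi')\ge p(\xi)\,p(\xi').
\]
A real-valued random field is \emph{monotone} if each of its finite-dimensional marginals is a weak limit of log-supermodular probability measures.
\end{defn}

\begin{theorem}\label{thm:main}
Every invariant monotone field $X$ is a factor of the direct product of an IID process and the Pinsker factor of $X$. In particular, $X$ is a factor of IID if and only if it has completely positive entropy, and this is the case if its tail is trivial.
\end{theorem}

No Markov property, finite energy or rate of decay of correlations is assumed. Marginals of log-supermodular measures are log-supermodular \cite{KR}. So, by backward martingale convergence, an extremal Gibbs measure is monotone as soon as its finite-volume conditional laws are log-supermodular. Theorem \ref{thm:main} therefore covers every invariant extremal phase of every such model, whether or not it is the largest or the smallest one.

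Ergodicity is not sufficient in Theorem \ref{thm:main}: take a field on $\Z^2$ that is constant on columns, with IID values on different columns. It is sufficient for connected ferromagnets.

\begin{theorem}\label{thm:ferro}
Let $V=\Gamma$. Let $J_{xy}=J_{yx}\ge0$ be invariant couplings with $J_{xx}=0$ and $\sum_yJ_{xy}<\infty$, such that the graph $\{J_{xy}>0\}$ is connected. Let $\lambda$ be a compactly supported probability measure on $\R$. Then every ergodic invariant Gibbs measure for the Hamiltonian $-\sum_{\{x,y\}}J_{xy}\xi_x\xi_y$ with single-spin measure $\lambda$ is a factor of IID.
\end{theorem}

Our last result concerns random surfaces. A \emph{height function} is a random $h:\Z^d\to\Z$, normalized by $h_0=0$, whose gradient $\nabla h$ is invariant under a finite-index subgroup $\Gamma$ of $\Z^d$. We call it \emph{monotone} if for every finite $\Lambda$ the function
\[
p_\Lambda(\xi):=\PP[\,h-\xi\text{ is constant on }\Lambda\,],\qquad \xi\in\Z^\Lambda,
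\]
satisfies the lattice condition. The gradient itself need not be a monotone field, and the heights may be delocalized.

\begin{theorem}\label{thm:height}
The gradient of a monotone height function is isomorphic to a Bernoulli shift if and only if it has completely positive entropy.
\end{theorem}

\begin{cor}\label{cor:height}
Consider integer heights on $\Z^d$ with Hamiltonian $\sum U_{xy}(h_x-h_y)$, where the potentials $U_{xy}:\Z\to\R\cup\{\infty\}$ are convex, $\Gamma$-periodic and of finite range. Every $\Gamma$-invariant extremal gradient Gibbs measure is isomorphic to a Bernoulli shift.
\end{cor}

For convex nearest-neighbor potentials tending to infinity, Sheffield \cite[Chapters 8 and 9]{She} proved the following. When $d=2$, for each slope in the interior of the set where the surface tension is finite, there is a unique ergodic gradient Gibbs measure of minimal specific free energy, and it is extremal. In any dimension, such a minimizer is extremal if it is rough. All these measures are thus Bernoulli. On $\Z^2$ they include square ice and uniform Lipschitz functions at every interior slope, and the solid-on-solid and discrete Gaussian models at every slope and temperature. The corollary also applies to the invariant extremal states of the six-vertex model with weights $\mathbf a,\mathbf b\le\mathbf c$.

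Our approach is to observe the field through Brownian noise, and to show that it can be recovered from the innovations $W$ of these observations, which form an IID process. We take two copies that are conditionally independent given $W$. Their observation paths solve the same stochastic control problem, whose objective is supermodular. The pointwise maximum and minimum of the two paths have the same total control cost as the original pair, so by amenability they are optimal up to a boundary error. It follows that at each site the difference of the two posterior means never changes sign. This difference is a martingale. We show that it is continuous, and complete positivity of the entropy makes it start from zero. Such a martingale vanishes, so the two copies agree. For height functions the same argument leaves one circle-valued degree of freedom, as in Tsirelson's equation \cite{Tsi}. We remove it using a theorem of Rudolph and Kammeyer.

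The observation process is Eldan's stochastic localization \cite{Eld}, in the form given in \cite{EM}. Its use for constructing factors of IID is due to Nam, Sly and Zhang \cite{NSZ}. Comparing two solutions with the same noise goes back to Yamada and Watanabe \cite{YW}, and the identity \eqref{eq:ito} below is the computation behind the variational formula in \cite{Leh}. Lattice operations on controlled paths appear in submodular games \cite{DFFN}. Our operation on pairs of heights is related to cluster swapping \cite{She} and to the discrete midpoints of \cite{KL}.

Bernoullicity was known for the plus state of the Ising model (Ornstein and Weiss; see \cite{Ada}), and for the free and wired random-cluster and Potts measures \cite{HJL}; see \cite{HS} for more general monotone models. These arguments start from a maximal or minimal boundary condition, which is not available for an intermediate phase or a delocalized surface. Among height functions, the known cases include square ice at slope zero \cite{RS1}, the flat six-vertex model with large $\mathbf c$ \cite{RS2}, and determinantal examples \cite{LS}. On the side of negative dependence, invariant strongly Rayleigh processes were recently shown to be factors of IID \cite{OA2}. Our results do not contain those of \cite{SZ} or \cite{OA1}, since we need both the lattice condition and amenability. Theorem \ref{thm:ferro} fails on regular trees at low temperature \cite{Lyo}. We do not know whether every invariant monotone field with trivial tail on a nonamenable group is a factor of IID.

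\section{Coupling of two copies}\label{sec:coupling}

We treat two cases together.

In the \emph{spin case}, $X$ is an invariant field with values in $[0,1]$. This loses no generality in Theorem \ref{thm:main}, since we may apply an increasing homeomorphism $\R\to(0,1)$ to each spin. We let $\Lambda_n=F_nV_0$, where $(F_n)$ is a right F{\o}lner sequence and $V_0$ is a set of orbit representatives, and we let $s_n=1/n$.

In the \emph{height case}, $V=\Z^d$ and $X=h$ is a monotone height function. We let $\Lambda_n=\{0,\dots,n-1\}^d$ and $s_n=n^{-d-2}$. The lattice condition for $p_{\{x,y\}}$ says that the law $q$ of $h_x-h_y$ satisfies $q(i)q(j)\le q(i+1)q(j-1)$ for $i<j$. So $q$ is log-concave and has exponential tails, and by the triangle inequality
\begin{equation}\label{eq:moment}
\E(h_x-h_y)^2\le c|x-y|^2 .
\end{equation}

Here and below $c$ is a positive constant that may change from line to line, and $|\cdot|$ on vectors is the Euclidean norm. For $x\in V$ let $F_n(x)=\{g\in\Gamma:gx\in\Lambda_n\}$. In both cases this is a F{\o}lner sequence of size comparable to $|\Lambda_n|$, and for each finite $R\subset V$,
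\begin{equation}\label{eq:folner}
R\subset g^{-1}\Lambda_n\quad\text{for all but $o(|\Lambda_n|)$ elements $g\in F_n(x)$.}
\end{equation}

\subsection{Observations and innovations}

Take independent standard Brownian motions $(B_x)_{x\in V}$, independent of $X$, and let
\[
Z_x(t):=X_x+B_x(t)/t,\qquad t>0.
\]
In the spin case, for $\Lambda\subset V$ we let $\cF^\Lambda_t$ be generated by $Z_x(r)$ for $x\in\Lambda$ and $0<r\le t$. In the height case we keep only the events that are unaffected by adding one integer to all of these variables. Equivalently, $\cF_t^\Lambda$ is then generated by the variables $Z_x(r)-N$, where $N=\lfloor Z_{x_0}(s)\rfloor$ for any fixed $x_0\in\Lambda$ and $0<s\le t$. In the spin case we put $N=0$. All $\sigma$-fields are completed. Define
\[
m^\Lambda_x(t):=Z_x(t)-t^{-1}\E[B_x(t)\mid\cF^\Lambda_t],\qquad x\in\Lambda .
\]
For $t\ge s$ we have $m_x^\Lambda(t)-N=\E[X_x-N\mid\cF_t^\Lambda]$. We refer to subtracting $N$ from $X$, $Z$ and $m^\Lambda$ as \emph{anchoring at time $s$}. After anchoring, $Z$ is adapted and $m^\Lambda$ is a square-integrable martingale on $[s,\infty)$. As $Z$ is continuous, the filtration is left-continuous, and we take the left-continuous version of $m^\Lambda$. Note that
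\begin{equation}\label{eq:mse}
\E(X_x-m_x^\Lambda(t))^2\le 1/t .
\end{equation}
We omit the superscript when $\Lambda=V$, and write $\cF_{0+}=\bigcap_{t>0}\cF_t$.

The \emph{innovations} are
\begin{equation}\label{eq:W}
W^\Lambda_x(t):=B_x(t)+\int_0^t(X_x-m^\Lambda_x(r))\,dr=tZ_x(t)-\int_0^tm^\Lambda_x(r)\,dr .
\end{equation}
The integrals converge by \eqref{eq:mse}. The second expression shows that the increments of $W^\Lambda$ are unaffected by anchoring, so $W^\Lambda$ is adapted. The first shows that the $W_x^\Lambda$ are continuous martingales with the same quadratic covariations as the $B_x$. By L\'evy's characterization they are independent $\cF_t^\Lambda$-Brownian motions. In particular $W=(W_x)_{x\in V}$ is an IID process, independent of $\cF_{0+}$. It is an equivariant function of $(X,B)$ in the spin case, and of $(\nabla h,B)$ in the height case.

Let $\cA$ be either $\cF_{0+}$ or the trivial $\sigma$-field, and let $\cG=\sigma(W)\vee\cA$. Take two copies $(X,B)$ and $(X',B')$ that share $\cG$ and are conditionally independent given $\cG$. This coupling is invariant (in the height case, as a coupling of gradients and noises). We use primes for the second copy, and let $\cH_t=\cF_t\vee\cF'_t$.

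\begin{lemma}\label{lem:immersion}
Every martingale for $(\cF_t)$ or for $(\cF_t')$ is a martingale for $(\cH_t)$.
\end{lemma}
\begin{proof}
Let $\eta$ and $\eta'$ be bounded and measurable with respect to $\cF_t$ and $\cF_t'$ respectively. The increments of $W$ after time $t$ are independent of $\cF_t'$. So $\E[\eta'\mid\cG]$ is measurable with respect to $\cA\vee\sigma(W(r):r\le t)\subset\cF_t$. For any integrable function $\zeta$ of the first copy, conditional independence gives
\[
\E[\zeta\eta\eta']=\E\big[\zeta\eta\,\E[\eta'\mid\cG]\big]=\E\big[\E[\zeta\mid\cF_t]\,\eta\,\E[\eta'\mid\cG]\big]=\E\big[\E[\zeta\mid\cF_t]\,\eta\eta'\big].
\]
Thus $\E[\zeta\mid\cH_t]=\E[\zeta\mid\cF_t]$, and the same holds for the second copy.
\end{proof}

We denote $M:=m-m'$ and $\delta:=Z-Z'$. Since the copies share $W$,
\begin{equation}\label{eq:delta}
\delta_x(t)=\frac1t\int_0^tM_x(r)\,dr,\qquad t\dot\delta_x=M_x-\delta_x\quad\text{for a.e.\ }t .
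\end{equation}
So $\delta_x$ is locally Lipschitz on $(0,\infty)$. In the spin case $|\delta_x|\le1$.

\subsection{Sorting the observations}

Fix a finite $\Lambda$. In the spin case let $\pi$ be any probability measure on $[0,1]^\Lambda$, and let $\pi_\Lambda$ be the law of $X|_\Lambda$. In the height case let $\pi=\pi_\Lambda$ be the infinite measure on $\Z^\Lambda$ with mass function $p_\Lambda$. Define
\[
\Phi_t(z):=\log\int e^{-t|z-\xi|^2/2}\,\pi(d\xi),\qquad t>0,\ z\in\R^\Lambda .
\]
Let $a(t,z)$ and $C(t,z)$ be the mean and the covariance matrix of the probability measure proportional to $e^{-t|z-\xi|^2/2}\pi(d\xi)$. These functions are smooth, and
\begin{equation}\label{eq:deriv}
\nabla\Phi_t=t(a-z),\qquad \nabla a=tC,\qquad \partial_t\Phi_t=-\tfrac12\big(|a-z|^2+\tr C\big).
\end{equation}

When $\pi=\pi_\Lambda$, Bayes' formula shows that $m^\Lambda(t)=a(t,Z(t))$, and that $C(t,Z(t))$ is the conditional covariance of the anchored $X|_\Lambda$ given $\cF_t^\Lambda$. To see this in the height case, note that the law of the anchored pair $(X|_\Lambda,Z|_\Lambda)$ is obtained by using $\pi_\Lambda$ as a prior and restricting to the observable event $\{\lfloor Z_{x_0}(s)\rfloor=0\}$.

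We call $\pi$ \emph{positive} if all entries of $C(t,z)$ are nonnegative for all $t,z$. Log-supermodular measures are positive by the FKG inequality \cite{KR}, and positivity passes to weak limits on $[0,1]^\Lambda$. Hence $\pi_\Lambda$ is positive whenever $X$ is monotone.

\begin{defn}
Let $\psi(u):=\dist(u,2\Z)$, applied to vectors coordinatewise. For $z,z'\in\R^\Lambda$ let
\[
z^\pm:=\tfrac12\big(z+z'\pm\psi(z-z')\big),\qquad
D_t(z,z'):=\Phi_t(z^+)+\Phi_t(z^-)-\Phi_t(z)-\Phi_t(z').
\]
\end{defn}
When $\|z-z'\|_\infty\le1$ we simply have $z^+=z\vee z'$ and $z^-=z\wedge z'$. In general, $z^-$ and $z^+$ are two consecutive layers obtained by sorting, at each site, all the integer translates of $z$ and $z'$.

\begin{lemma}\label{lem:sort}
Suppose that $\pi$ is positive, and in the spin case that $\|z-z'\|_\infty\le1$. Then
\[
a_x(t,z^+)-a_x(t,z^-)\in[0,1]\ \text{ for all }x\in\Lambda,\qquad
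0\le D_t(z,z')\le \tfrac t2|\Lambda|+\tfrac t4|z-z'|^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:deriv}, $a$ is increasing in $z$ and $\Phi_t$ is supermodular. In the spin case $a_x\in[0,1]$. In the height case $a(t,z+\one)=a(t,z)+\one$ and $\Phi_t(z+\one)=\Phi_t(z)$, where $\one$ is the all-ones vector. As $z^-\le z^+\le z^-+\one$, the first claim follows.

In the spin case $D_t\ge0$ is just supermodularity. In the height case let $A=(z+z')/2$ and $f(u)=\Phi_t(A+u/2)+\Phi_t(A-u/2)$. For $k\in\Z$, apply supermodularity to $A+u/2$ and $A-u/2+k\one$, and then subtract $k\one$ from either the minimum or the maximum. This gives
\[
f(u)\le f\big((k\pm|u_x-k|)_{x\in\Lambda}\big)
\]
for both signs. These foldings preserve $\psi(u)$, and finitely many of them bring every coordinate into $[0,1]$: fold upward at $0$, and then downward at $K,K-1,\dots,1$ for a large $K$. Hence $f(u)\le f(\psi(u))$, and taking $u=z-z'$ gives $D_t\ge0$.

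For the upper bound, $G(z)=\Phi_t(z)+t|z|^2/2$ is convex with gradient $ta$. With $A=(z+z')/2$ in either case,
\[
D_t\le G(z^+)+G(z^-)-2G(A)+\tfrac t4|z-z'|^2
\le \tfrac t2\big\langle\psi(z-z'),\,a(t,z^+)-a(t,z^-)\big\rangle+\tfrac t4|z-z'|^2 .
\]
The inner product is at most $|\Lambda|$ by the first claim.
\end{proof}

We now sort the two observation processes. Fix $s>0$, anchor both copies at time $s$ using the same $x_0\in\Lambda$, and restrict all vectors to $\Lambda$. Let $Z^\pm(t)$ be obtained from the pair $Z(t),Z'(t)$, and let
\[
\beta_x:=\frac{d}{dt}\big(t\,\psi(\delta_x(t))\big),\qquad b^\pm:=\tfrac12(m+m'\pm\beta).
\]
By \eqref{eq:W} we have $d(tZ^\pm)=b^\pm dt+dW$. The next estimate says that the sorted processes have nearly the correct drift.

\begin{prop}\label{prop:control}
If $\pi$ is positive, then for $0<s<T$,
\begin{equation}\label{eq:control}
\E\int_s^T\Big(|b^+-a(t,Z^+)|^2+|b^--a(t,Z^-)|^2\Big)dt
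\le 2\,\E D_s(Z(s),Z'(s))+2\,\E\int_s^T|m-a(t,Z)|^2dt .
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lem:immersion}, $W$ is an $\cH_t$-Brownian motion. If $Y$ is adapted and $d(tY)=b\,dt+dW$, then It\^o's formula and \eqref{eq:deriv} give
\begin{equation}\label{eq:ito}
d\Phi_t(Y)=\Big(\tfrac12|b-Y|^2-\tfrac12|b-a(t,Y)|^2-\frac{|\Lambda|}{2t}\Big)dt+\langle a(t,Y)-Y,dW\rangle .
\end{equation}
We apply this to $Z^+,Z^-,Z,Z'$. Let $v=\frac12(m-Z+m'-Z')$. By \eqref{eq:delta},
\[
m-Z=v+\tfrac t2\dot\delta,\qquad m'-Z'=v-\tfrac t2\dot\delta,\qquad b^\pm-Z^\pm=v\pm\tfrac t2\tfrac d{dt}\psi(\delta).
\]
We have $\dot\delta_x=0$ at almost every time when $\delta_x\in\Z$. So $|\frac d{dt}\psi(\delta_x)|=|\dot\delta_x|$ almost everywhere, and the parallelogram identity gives
\[
|b^+-Z^+|^2+|b^--Z^-|^2=|m-Z|^2+|m'-Z'|^2 .
\]
Thus the first and third drift terms of \eqref{eq:ito} cancel in $D_t(Z,Z')$, and
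\[
D_t(Z,Z')+\frac12\int_s^t\Big(|b^+-a(r,Z^+)|^2+|b^--a(r,Z^-)|^2-|m-a(r,Z)|^2-|m'-a(r,Z')|^2\Big)dr
\]
is a local martingale on $[s,\infty)$. Its initial value is integrable by Lemma \ref{lem:sort}. We stop it along a localizing sequence, use $D_t\ge0$, and pass to the limit by monotone convergence. The two copies contribute equally to the right side of \eqref{eq:control}.
\end{proof}

\section{Agreement of the copies}\label{sec:agree}

We now prove the theorems. The key property of the coupling is the following.

\begin{prop}\label{prop:sign}
Suppose that $X$ is monotone. Almost surely, for every $x\in V$ and $j\in\Z$, the function $M_x-j$ does not take both a positive and a negative value on $(0,\infty)$.
\end{prop}

We also need three lemmas on the observations, whose proofs are in Appendix \ref{app:obs}.

\begin{lemma}\label{lem:error}
For each fixed $T$ we have $\sum_{x\in\Lambda_n}\E\int_{s_n}^T(m_x-m_x^{\Lambda_n})^2dt=o(|\Lambda_n|)$. Moreover, for any positive $\pi$ on $\Lambda_n$, and with anchoring at time $s_n$, we have $\E D_{s_n}(Z(s_n),Z'(s_n))=o(|\Lambda_n|)$.
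\end{lemma}

\begin{lemma}\label{lem:cont}
If $X$ is monotone, then each $m_x$ is almost surely continuous on $(0,\infty)$.
\end{lemma}

\begin{lemma}\label{lem:zero}
The $\sigma$-field $\cF_{0+}$ is contained in the Pinsker $\sigma$-field of $X$ (of $\nabla h$ in the height case). The latter is trivial if the tail is trivial.
\end{lemma}

Finally we use an elementary fact.

\begin{lemma}\label{lem:mart}
A continuous martingale $L$ with $L(0)=0$, which almost surely does not take both signs, is identically zero.
\end{lemma}
\begin{proof}
Let $\tau$ be the first time that $|L|=\varepsilon$. On $\{\tau\le T\}$ we have $|L(T)|=\operatorname{sgn}(L(\tau))L(T)$. Optional stopping gives $\E|L(T)|\le\varepsilon\PP[\tau>T]+\varepsilon\PP[\tau\le T]=\varepsilon$, for every $\varepsilon>0$.
\end{proof}

We first deduce Theorem \ref{thm:main}, and then prove the proposition.

\begin{proof}[Proof of Theorem \ref{thm:main}]
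Take $\cA=\cF_{0+}$. As $t\downarrow0$, both $m_x(t)$ and $m'_x(t)$ converge almost surely to $\E[X_x\mid\cF_{0+}]$. By Lemmas \ref{lem:immersion} and \ref{lem:cont}, $M_x$ is a continuous martingale starting from $0$. Proposition \ref{prop:sign} and Lemma \ref{lem:mart} show that $M_x\equiv0$. Letting $t\to\infty$ and using \eqref{eq:mse}, we get $X=X'$.

The copies are conditionally independent given $\cG$, so $X$ is measurable with respect to $\cG=\sigma(W)\vee\cF_{0+}$. These two $\sigma$-fields are invariant and independent, and $W$ is an equivariant IID process. Lemma \ref{lem:zero} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
Apply Proposition \ref{prop:control} with $\Lambda=\Lambda_n$, $\pi=\pi_{\Lambda_n}$ and $s=s_n$. Then $a(t,Z)=m^{\Lambda_n}$, so the right side of \eqref{eq:control} is $o(|\Lambda_n|)$ by Lemma \ref{lem:error}. Since $\beta=b^+-b^-$, Lemma \ref{lem:sort} gives
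\[
\dist(\beta_x,[0,1])\le|b_x^+-a_x(t,Z^+)|+|b_x^--a_x(t,Z^-)| .
\]
Hence, for fixed $0<s<T$,
\[
\sum_{x\in\Lambda_n}\E\int_s^T\dist(\beta_x,[0,1])^2\,dt=o(|\Lambda_n|).
\]
Adding an integer to $\delta_x$ either preserves $\beta_x$ or replaces it by $1-\beta_x$. So the summand does not depend on the anchoring or on the normalization of the heights, and it depends only on the orbit of $x$. It is therefore zero. We now drop the anchoring, and conclude that almost surely $\beta_x(t)\in[0,1]$ for almost every $t>0$.

Suppose that $\delta_x(t)\in(k,k+1)$ with $k\in\Z$. By \eqref{eq:delta}, $\beta_x=M_x-k$ if $k$ is even, and $\beta_x=k+1-M_x$ if $k$ is odd. So $M_x(t)\in[k,k+1]$ for almost every such $t$. For almost every $t$ with $\delta_x(t)\in\Z$ we have $\dot\delta_x=0$, and so $M_x=\delta_x$. Thus, for every $j\in\Z$,
\[
(\delta_x-j)(M_x-j)\ge0\quad\text{for a.e.\ }t .
\]
Let $I(t)=t(\delta_x(t)-j)=\int_0^t(M_x(r)-j)\,dr$. We have shown that $I\dot I\ge0$ almost everywhere, so $|I|$ is nondecreasing. As $I$ is continuous, it does not change sign, and it is monotone. Its derivative $M_x-j$ is left-continuous, and so it does not take both signs.
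\end{proof}

\subsection{Ergodic ferromagnets}

Here the marginals of $X$ are not known in advance to be log-supermodular, so we use the free boundary condition as the reference measure.

\begin{proof}[Proof of Theorem \ref{thm:ferro}]
After an affine change of the spins, absorbing linear terms into $\lambda$, we may assume that $\lambda$ is supported in $[0,1]$. We may also assume that it is not a point mass. Let $X$ have the given Gibbs measure as its law, and take $\cA$ trivial. On $\Lambda=\Lambda_n$ let
\[
\pi(d\xi)\propto\exp\Big(\sum_{\{x,y\}\subset\Lambda}J_{xy}\xi_x\xi_y\Big)\prod_{x\in\Lambda}\lambda(d\xi_x),
\]
which is log-supermodular. By the Gibbs property,
\[
\Big|\log\frac{d\pi_\Lambda}{d\pi}\Big|\le\kappa_n:=\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}=o(|\Lambda_n|).
\]
So the functions $\Phi_t$ for $\pi$ and for $\pi_\Lambda$ differ by at most $\kappa_n$. Apply \eqref{eq:ito} to both, with $Y=Z$ and $b=m$, and subtract. The stochastic integral then has a bounded integrand, and with $a$ referring to $\pi$ we get
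\[
\E\int_{s_n}^T|m-a(t,Z)|^2dt\le4\kappa_n+\E\int_{s_n}^T|m-m^{\Lambda}|^2dt=o(|\Lambda_n|).
\]
Thus the left side of \eqref{eq:control} is also $o(|\Lambda_n|)$. We have $Z^+=Z\vee Z'$, and $b^+_x=m_x$ at almost every time when $\delta_x\ge0$. Combining the two estimates,
\begin{equation}\label{eq:ferro}
\sum_{x\in\Lambda_n}\E\int_{s_n}^T 1_{\{\delta_x\ge0\}}\big(a_x(t,Z\vee Z')-a_x(t,Z)\big)^2dt=o(|\Lambda_n|).
\end{equation}

Let $x,y\in\Lambda$ with $J_{xy}>0$, and let $R>1$. We claim that $C_{xy}(t,z)\ge c>0$ whenever $t\le R$ and $|z_x|,|z_y|\le R+1$, with $c$ independent of $\Lambda$ and of the other coordinates of $z$. Condition on the spins in $\Lambda\setminus\{x,y\}$. The conditional means of $\xi_x$ and $\xi_y$ are increasing in those spins, so they have nonnegative covariance by the FKG inequality. The conditional law of $(\xi_x,\xi_y)$ is proportional to
\[
\exp\big(J_{xy}\xi_x\xi_y+u\xi_x+v\xi_y-t(\xi_x^2+\xi_y^2)/2\big)\,\lambda(d\xi_x)\lambda(d\xi_y),
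\]
with $(u,v,t)$ in a fixed compact set. Its covariance is continuous in $(u,v,t)$. It is strictly positive, because the mean of $\xi_y$ given $\xi_x$ is strictly increasing. The law of total covariance proves the claim.

Write $\delta_y^-=\max(-\delta_y,0)\le1$. We pass from $Z$ to $Z\vee Z'$ by raising the $y$ coordinate first. By the claim and \eqref{eq:deriv}, $a_x(t,Z\vee Z')-a_x(t,Z)\ge ct\delta_y^-$ when $t\le R$ and $|Z_x|,|Z_y|\le R$. We insert this in \eqref{eq:ferro} for all translates of the pair $(x,y)$ inside $\Lambda_n$. By invariance,
\[
\E\int_{1/R}^R 1_{\{\delta_x\ge0,\ |Z_x|\le R,\ |Z_y|\le R\}}\,(\delta_y^-)^2\,dt=0 .
\]
Now let $R\to\infty$ and use connectivity. For almost every $t$, almost surely the $\delta_x(t)$ are either all nonnegative or all negative. Letting $t\to\infty$, we find that almost surely $X\ge X'$ or $X\le X'$.

The event $E=\{X\ge X'\}$ is invariant. By ergodicity, $\PP[E\mid X]$ and $\PP[E\mid X']$ are constant. So $\E[(X_x-X'_x)1_E]=0$, and $X=X'$ on $E$. By symmetry $X=X'$ almost surely, and hence $X$ is an equivariant function of $W$.
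\end{proof}

\subsection{Height functions}

A \emph{circle extension} of a $\Gamma$-action $\omega\mapsto\omega^g$ is a skew product $(\omega,\theta)\mapsto(\omega^g,\theta+\varphi_g(\omega))$, where $\theta$ is uniform on $\R/\Z$ and $\varphi$ is a measurable cocycle. The next lemma is derived from known results in Appendix \ref{app:circle}.

\begin{lemma}\label{lem:circle}
Let $Y$ be a stationary process on $\Z^d$ with countable state space and completely positive entropy. If $Y$ is a factor of a circle extension of an IID process, then it is isomorphic to a Bernoulli shift.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Suppose that $\nabla h$ has completely positive entropy; the converse direction is standard. By Lemma \ref{lem:zero}, $\cF_{0+}$ is trivial and $\cG=\sigma(W)$. Since $m_x(t)-m_y(t)=\E[h_x-h_y\mid\cF_t]$, we have $M_x(t)-M_y(t)\to0$ as $t\downarrow0$.

By Proposition \ref{prop:sign}, each $M_x$ stays for all time in a random interval $[k,k+1]$ with $k\in\Z$. For each $s>0$, the process $M_x(t)-M_x(s)$, $t\ge s$, is therefore an $\cH_t$-martingale bounded by $1$. By orthogonality of increments, $M_x(1)-M_x(s)$ converges in $L^2$ as $s\downarrow0$. So $M_x(s)$ converges in probability to a limit $\Theta$, which does not depend on $x$. The process $M_x-\Theta$ is a martingale, continuous by Lemma \ref{lem:cont}, and it tends to $0$ almost surely as $t\downarrow0$.

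As $M_x(s)$ modulo $1$ is $\cH_s$-measurable, the event $\{\Theta\in\Z\}$ belongs to $\cH_{0+}$. Applying Lemma \ref{lem:mart} to $1_{\{\Theta\in\Z\}}(M_x-\Theta)$, we see that $M_x\equiv\Theta$ on this event. Off this event, Proposition \ref{prop:sign} keeps every $M_x$ in $[\lfloor\Theta\rfloor,\lfloor\Theta\rfloor+1]$. Letting $t\to\infty$, we conclude that almost surely
\begin{equation}\label{eq:two}
h-h'\ \text{ takes values in a set of two consecutive integers.}
\end{equation}

This determines the conditional law of $h$ given $W$. Let $\bar h_x=\E[h_x\mid W]$. Recall that $h_0=h_0'=0$, and that $h,h'$ are independent samples from this conditional law. By \eqref{eq:two}, $h_x$ is conditionally supported on two consecutive integers. So it equals $\lfloor\bar h_x\rfloor+1$ on an event $E_x$ of conditional probability $\bar h_x-\lfloor\bar h_x\rfloor$, and it equals $\lfloor\bar h_x\rfloor$ otherwise. The events $E_x$ are nested up to conditional null sets. Indeed, if both $E_x\setminus E_y$ and $E_y\setminus E_x$ had positive conditional probability, then $h-h'$ could take both values $1$ and $-1$. It follows that $h$ has the same law as
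\[
\big(\lfloor\bar h_x+\theta\rfloor\big)_{x\in\Z^d},
\]
where $\theta$ is uniform on $[0,1)$ and independent of $W$.

For $g\in\Gamma$ let $W^g=(W_{g+x})_x$. By equivariance, $\bar h_x(W^g)=\bar h_{g+x}(W)-\bar h_g(W)$. Hence $(W,\theta)\mapsto(W^g,\theta+\bar h_g(W)\bmod1)$ defines a circle extension of $W$, and the gradient of $\lfloor\bar h+\theta\rfloor$ is a factor of it. As $\Gamma\cong\Z^d$, Lemma \ref{lem:circle} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:height}]
An extremal gradient Gibbs measure is trivial on the tail $\bigcap_\Delta\mathcal T_\Delta$, where $\Delta$ is finite and $\mathcal T_\Delta=\sigma(h_x-h_y:x,y\notin\Delta)$. By Lemma \ref{lem:zero} it has completely positive entropy, so we only need to check that $h$ is monotone.

Take $\Delta\supset\Lambda$, condition on $\mathcal T_\Delta$, and let $\eta$ represent the heights outside $\Delta$. For $\xi\in\Z^\Delta$ and $k\in\Z$, let $w(\xi,k)$ be the Boltzmann weight, from the pairs meeting $\Delta$, of the configuration equal to $\xi$ on $\Delta$ and to $\eta+k$ outside. Each term of the energy is a convex function of the difference of two coordinates of $(\xi,k)$, so $w$ satisfies the lattice condition. So does its sum over $k$ and $\xi|_{\Delta\setminus\Lambda}$. As $w(\xi,k)=w(\xi-k\one,0)$, this sum is a constant multiple of $\PP[h-\xi\text{ is constant on }\Lambda\mid\mathcal T_\Delta]$. This conditional probability converges almost surely to $p_\Lambda(\xi)$ as $\Delta\uparrow\Z^d$.
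\end{proof}

\appendix

\section{Estimates on the observation process}\label{app:obs}

\begin{proof}[Proof of Lemma \ref{lem:error}]
Let $e_x^\Lambda(t)=\E(X_x-m_x^\Lambda(t))^2$, so that $\E(m_x-m_x^\Lambda)^2=e_x^\Lambda-e_x^V$. For fixed $t$ this difference is at most $1/t$, and it is invariant under translating $x$ and $\Lambda$ together. By martingale convergence it decreases to $0$ as $\Lambda\uparrow V$. By \eqref{eq:folner}, its average over $x\in\Lambda_n$, with $\Lambda=\Lambda_n$, tends to $0$.

It remains to dominate $e_x^{\Lambda_n}(t)$ on $[s_n,T]$ by a fixed function integrable on $(0,T]$. In the spin case, or when $t\ge1$, it is at most $1$. In the height case with $s_n\le t\le1$, take a box $Q\subset\Lambda_n$ containing $x$, of side $\ell=\lceil t^{-1/(d+2)}\rceil\le n$. Estimate the anchored $h_x$ by the average of the anchored $Z(t)$ over $Q$. By \eqref{eq:moment},
\[
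e_x^{\Lambda_n}(t)\le c\ell^2+\frac1{t\ell^d}\le c\,t^{-2/(d+2)},
\]
which is integrable. Dominated convergence gives the first claim.

For the second claim we use the upper bound in Lemma \ref{lem:sort}. In the spin case it gives $D_{s_n}\le s_n|\Lambda_n|$. In the height case, anchoring makes $|\delta_{x_0}(s_n)|\le1$. By \eqref{eq:delta}, $\delta_x-\delta_{x_0}$ is a time average of $M_x-M_{x_0}$, whose $L^2$ norm is at most $2\|h_x-h_{x_0}\|_2\le cn$. So $\E D_{s_n}\le cs_nn^2|\Lambda_n|=o(|\Lambda_n|)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Fix $0<s<T$ and a finite $\Lambda$. Anchor at time $s$, take $\pi=\pi_\Lambda$, and write $C=C(t,Z(t))$. The process $m^\Lambda=a(t,Z)$ is an $\cF_t^\Lambda$-martingale, so It\^o's formula with \eqref{eq:W} and \eqref{eq:deriv} gives $dm^\Lambda=C\,dW^\Lambda$. Since $C_{xy}=\E[X_xX_y\mid\cF_t^\Lambda]-m_x^\Lambda m_y^\Lambda$, the process $C_{xy}+\int_s^t(C^2)_{xy}\,dr$ is a martingale. All entries of $C$ are nonnegative. Therefore
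\[
\chi_x^\Lambda(t):=\sum_{y\in\Lambda}C_{xy}
\]
is a nonnegative continuous supermartingale, and
\begin{equation}\label{eq:qv}
\frac d{dt}\langle m_x^\Lambda\rangle=\sum_yC_{xy}^2\le(\chi_x^\Lambda)^2 .
\end{equation}
Estimating $\sum_xX_x$ by $\sum_xZ_x(s)$, we also have
\[
\sum_{x\in\Lambda}\E\chi_x^\Lambda(s)=\E\Var\Big(\sum_{x\in\Lambda}X_x\,\Big|\,\cF_s^\Lambda\Big)\le\frac{|\Lambda|}s .
\]

Now fix $x$. By Markov's inequality, at least half of the $g\in F_n(x)$ satisfy $\E\chi_{gx}^{\Lambda_n}(s)\le c/s$. By \eqref{eq:folner} we can choose such elements $g_n$ so that the sets $\Delta_n=g_n^{-1}\Lambda_n$ eventually contain each finite subset of $V$. The maximal inequality for supermartingales gives
\[
\PP\Big[\sup_{t\ge s}\chi_x^{\Delta_n}(t)\ge K\Big]\le\frac c{sK}.
\]
Stop $m_x^{\Delta_n}$ when $\chi_x^{\Delta_n}$ first is at least $K$. By \eqref{eq:qv} and the Burkholder--Davis--Gundy inequality, an increment of the stopped process over a time interval of length $u$ has fourth moment at most $cK^4u^2$. By Kolmogorov's criterion, and since $K$ is arbitrary, the processes $m_x^{\Delta_n}(\cdot)-m_x^{\Delta_n}(s)$ are tight in $C[s,T]$. At each time they converge in $L^2$ to $m_x(\cdot)-m_x(s)$. So the latter has the finite-dimensional distributions of a continuous process. Being left-continuous, it is almost surely continuous on $(s,T]$.
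\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
We write $H$ for Shannon entropy and $I$ for mutual information. For a function $\zeta$ of the field, $\zeta_g$ is its translate by $g$, and $\zeta_F=(\zeta_g)_{g\in F}$.

The process $B$ is a Brownian motion in the filtration $\sigma(X,B(r):r\le t)$. So it is independent of $\sigma(X)\vee\cF_{0+}$, and hence $\cF_{0+}\subset\sigma(X)$. We claim that
\begin{equation}\label{eq:info}
\lim_{t\downarrow0}\ \limsup_{n\to\infty}\ \frac{I(X;\cF_t^{\Lambda_n})}{|\Lambda_n|}=0 .
\end{equation}
The observations up to time $t$ carry the same information about $X$ as $Z(t)$, and the relative entropy of $N(u,1/t)$ with respect to $N(u',1/t)$ is $t(u-u')^2/2$. In the spin case this gives $I(X;\cF_t^{\Lambda_n})\le t|\Lambda_n|/2$. In the height case, cut $\Lambda_n$ into blocks along the grid $\ell\Z^d$, and let $\hat h$ be the restriction of $h$ to $\ell\Z^d\cap\Lambda_n$. By \eqref{eq:moment}, the height difference between neighboring grid points has entropy at most $c\log(\ell+1)$. Comparing each height with the height at the corner of its block, we get
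\[
I(X;\cF_t^{\Lambda_n})\le H(\hat h)+I\big(h;Z(t)|_{\Lambda_n}\mid\hat h\big)\le c(n/\ell+1)^d\log(\ell+1)+ct\ell^2n^d .
\]
Letting $n\to\infty$, then $t\downarrow0$, and then $\ell\to\infty$ proves \eqref{eq:info}.

Let $\zeta$ be finite-valued and $\cF_{0+}$-measurable, and let $F=F_n(x)$. Then
\[
H(\zeta_F)\le I(X;\cF_t^{\Lambda_n})+\sum_{g\in F}H(\zeta_g\mid\cF_t^{\Lambda_n}).
\]
As $\zeta$ is $\cF_t$-measurable, $H(\zeta\mid\cF_t^\Lambda)\downarrow0$ as $\Lambda\uparrow V$. So the sum is $o(|\Lambda_n|)$ by \eqref{eq:folner}. By \eqref{eq:info}, the process $(\zeta_g)$ has entropy zero. This proves the first statement.

The second statement is standard, and we recall the argument. Suppose that the tail is trivial, and that $\zeta$ is finite-valued with $H(\zeta)>3\varepsilon>0$. Choose a finite-valued local function $\zeta'$ with $H(\zeta\mid\zeta')+H(\zeta'\mid\zeta)<\varepsilon$. There is a finite $K\subset\Gamma$ with $H(\zeta'\mid\zeta'_g,\,g\notin K)\ge H(\zeta')-\varepsilon$. Every finite $F\subset\Gamma$ contains a set $S$ with $|S|\ge|F|/(2|K|+1)$ and $g^{-1}g'\notin K$ for all distinct $g,g'\in S$. Then
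\[
H(\zeta_F)\ge H(\zeta'_S)-\varepsilon|S|\ge(H(\zeta)-3\varepsilon)|S|,
\]
so $(\zeta_g)$ has positive entropy.
\end{proof}

\section{Circle extensions of Bernoulli shifts}\label{app:circle}

We use the following results on $\Z^d$-actions, where Bernoulli shifts may have infinite entropy.
\begin{enumerate}
\item Almost every ergodic component of a circle extension of an ergodic action is isomorphic to an ergodic extension of that action by a closed subgroup of the circle \cite{Zim}.
\item An ergodic compact group extension of a Bernoulli shift is isomorphic to the direct product of a Bernoulli shift and an ergodic, possibly trivial, rotation of a compact abelian group. This is due to Rudolph \cite{Rud} for $d=1$ and to Kammeyer \cite{Kam} for all $d$.
\item Factors of Bernoulli shifts, $\bar d$-limits of finite-valued Bernoulli processes, and actions generated by an increasing sequence of Bernoulli factors are Bernoulli \cite{OW}.
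\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:circle}]
By truncation and (3), we may assume that $Y$ is finite-valued. Since $Y$ is ergodic, it is a factor of almost every ergodic component of the extension. By (1) and (2) we can write $Y_g=f_g(\omega,r)$ equivariantly, where $\omega$ is an IID process and $r$ is an independent Haar-distributed point of a group rotation.

Complete positivity of the entropy implies that $Y$ is weakly mixing. For a nontrivial character $\gamma$, the function $\E[\gamma(r)\mid Y]$ satisfies an eigenvalue equation and has mean zero, so it vanishes. Thus $Y$ is independent of $r$. In other words, $f(\omega,r)$ has the law of $Y$ for almost every fixed $r$.

Independently of $(\omega,r)$, take the Voronoi partition of $\Z^d$ for a site percolation of density $\varepsilon$, with ties broken lexicographically. Its cells are finite. For each cell $A$, let $\omega^A$ agree with $\omega$ on $A$ and consist of fresh independent labels off $A$. Put $\tilde Y_g=f_g(\omega^A,r)$ for $g\in A$. Given the partition and $r$, the $\omega^A$ are independent copies of $\omega$. So the restrictions $\tilde Y|_A$ are independent, each with the law of $Y|_A$. Hence $\tilde Y$ has the law of a factor of IID, and it is Bernoulli by (3).

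The pair $(Y,\tilde Y)$ is stationary. As $\varepsilon\to0$, the cell of the origin contains any fixed ball with probability tending to $1$. Approximating $f_0$ by a function of $r$ and finitely many coordinates of $\omega$, we get $\PP[\tilde Y_0\ne Y_0]\to0$. So $Y$ is a $\bar d$-limit of Bernoulli processes, and it is Bernoulli by (3).
\end{proof}

\end{document}
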